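\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{On the Approximation Ratio of Random Insertion\\ in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a set of $n$ cities in $\RR^d$. An \emph{insertion heuristic} builds a traveling salesman tour by adding the cities one at a time, each where it lengthens the tour the least. \emph{Random insertion} takes the cities in uniformly random order. In the plane, its worst-case expected approximation ratio was known to be $O(\log n)$ (Rosenkrantz, Stearns, and Lewis, 1977) and $\Omega(\log\log n/\log\log\log n)$ (Azar, 1994).

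We show that the ratio is $(\log n)^{1/2+o(1)}$ in every dimension $d\ge 2$:
(i)~for every insertion order, we bound the length of the tour in terms of how evenly the order subdivides an optimal tour;
(ii)~we deduce that the ratio of random insertion is $O\bigl(\sqrt{\log n}\,(\log\log n)^3\bigr)$, with a constant independent of $d$; and
(iii)~we construct planar instances on which the ratio is $\Omega\bigl(\sqrt{\log n}/\log\log n\bigr)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

If a tour is built by inserting one city after another, how much does the order of the cities matter? In 1977, Rosenkrantz, Stearns, and Lewis~\cite{RSL77} proved that, in any metric space, every order gives a tour at most $\lceil\log n\rceil+1$ times longer than the optimum. They also showed that two particular rules, \emph{nearest insertion} and \emph{cheapest insertion}, achieve the ratio~$2$. On geometric instances, however, a random order typically does better than either rule~\cite{Be92,JM02}.

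Superconstant lower bounds appeared in 1994. Bafna, Kalyanasundaram, and Pruhs~\cite{BKP94} and Azar~\cite{Az94} found planar instances and orders with ratio $\Omega(\log n/\log\log n)$. Azar also proved that random insertion can have ratio $\Omega(\log\log n/\log\log\log n)$ in the plane. Constant ratios are known for certain random inputs, such as random shortest path metrics~\cite{BEMR15}. For worst-case Euclidean inputs, as far as we know, the published bounds for random insertion have not changed since then, and they are exponentially far apart.

We determine the correct power of $\log n$. Our approach is related to the work of Chen, Dumitrescu, Mulzer, and T\'oth~\cite{CDMT21} on polygonal chains in which every triple of vertices satisfies an ellipse condition. They bound the length of such a chain from above by sorting its edges into dyadic classes and applying a packing argument to each class. They bound it from below by a Koch-type recursion whose parts are kept apart by nested convex regions. An insertion heuristic is also governed by a condition on triples: the new city lies on the boundary of an ellipse whose foci are its two neighbors, and in the interior of no ellipse of the same excess around a tour edge. Our proofs for this condition share the broad outline of multiscale packing and a self-similar construction.

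Two further lines of work enter the proofs. For the upper bound, packing is combined with the analyst's traveling salesman theorem of Jones~\cite{Jo90}, which says that a curve of finite length is nearly straight at most locations and scales. This theorem has previously been used to analyze a local variant of farthest insertion for spanning trees~\cite{Sc07}. For the lower bound, we borrow two ideas: making the heuristic traverse ever finer curves while the optimum follows only the last one~\cite{Az94,BKP94}, and steering a random order by clusters of decreasing sizes~\cite{Az94}. Our construction differs in that the curves are ellipses and the order is enforced only locally.

\paragraph{Definitions.}
The \emph{excess} of an edge $uv$ at a point $p$ is
\[
\exc(u,p,v)=|up|+|pv|-|uv|.
\]
Let $p_1,\dots,p_n$ be an ordering of $S\subset\RR^d$. We start from a loop at $p_1$. Each subsequent city $p$ is inserted into a tour edge of minimum excess at $p$, and this excess is the \emph{cost} $c(p)$. Ties may be broken arbitrarily. The final tour has length $T=\sum_p c(p)$; sums over cities always omit~$p_1$.

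Fix an optimal tour $\Gamma$, viewed as a closed polygonal curve, and let $L$ be its length. For $p\ne p_1$, let $r(p)$ be the distance from $p$ to the nearest earlier city. Walking from $p$ along $\Gamma$ in the two directions, let $p^-$ and $p^+$ be the first earlier cities that we meet. The \emph{gap} $g(p)$ is the length of the arc of $\Gamma$ from $p^-$ through $p$ to $p^+$, and the \emph{total gap} of the order is $G=\sum_p g(p)$. Since $g(p_2)=L$, we have $G\ge L$.

A \emph{scale} is an integer power of $2$. A set is \emph{$\rho$-separated} if its pairwise distances are at least $\rho$. We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$, and $\log$ denotes the binary logarithm.

\paragraph{Our results.}
In Section~\ref{sec:upper} we prove two upper bounds, both independent of the dimension:
(i)~$T\lesssim(\log\log n)^3\sqrt{LG}$ for every order, and
(ii)~$\EE\,T\lesssim\sqrt{\log n}\,(\log\log n)^3\,L$ for a random order.
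In particular, a random order is asymptotically better than the worst order.

In Section~\ref{sec:lower} we construct, for every large $n$, a planar set of $n$ cities with $\EE\,T\gtrsim L\sqrt{\log n}/\log\log n$. Hence the ratio of random insertion is $(\log n)^{1/2+o(1)}$ for every $d\ge2$. A factor of $(\log\log n)^4$ remains between the two bounds.

\section{Upper Bounds in Euclidean Space}\label{sec:upper}

Our first bound is deterministic.

\begin{theorem}\label{thm:gap}
For every set of $n\ge4$ cities in $\RR^d$ and every order, $T\lesssim(\log\log n)^3\sqrt{LG}$.
\end{theorem}

The second follows by the usual count of records, as for random search trees~\cite{De88}.

\begin{theorem}\label{thm:random}
For every set of $n\ge4$ cities in $\RR^d$, random insertion satisfies
\[
\EE\,T\lesssim\sqrt{\log n}\,(\log\log n)^3\,L.
\]
\end{theorem}

\begin{proof}
Fix an edge $e$ of $\Gamma$ and a direction, and list the cities as $q_1,\dots,q_n$ in this direction, starting just after $e$. The walk from $q_j$ back to an earlier city uses $e$ only if $q_j$ comes first among $q_1,\dots,q_j$. This has probability $1/j$. Summing over $j$, both directions, and all edges gives $\EE\,G\le2(1+\ln n)L$. Now apply Theorem~\ref{thm:gap} and Jensen's inequality.
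\end{proof}

The idea behind Theorem~\ref{thm:gap} is as follows. A city $p$ always costs at most $2r(p)$. Suppose that near $p$ the curve $\Gamma$ is straight up to an angle $\theta$, and that some tour edge runs past $p$ from a vertex within distance $g(p)$. Then $p$ also costs $O(\theta^2g(p))$. The geometric mean of the two bounds is $O\bigl(\sqrt{\theta^2r(p)}\sqrt{g(p)}\bigr)$, and the terms $\theta^2r(p)$ add up to little more than $L$. Most of the work concerns the cities for which no such edge exists.

Throughout this section, $\Lambda$ is the least scale with $\Lambda\ge\max\{64,\log n+2\}$, and $J=5\log\Lambda\lesssim\log\log n$. Let $\rho(p)$ be the largest scale not exceeding $r(p)$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(i)] $c(p)\le2r(p)$, $r(p)\le g(p)$, and $\sum_p\exc(p^-,p,p^+)=L$.
\item[(ii)] For $\rho\le L$, a $\rho$-separated set of cities has at most $L/\rho$ elements. The cities with $\rho(p)=\rho$ form such a set. Consequently, $\sum_p r(p)\lesssim\Lambda L$.
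\item[(iii)] Let $a=\min\{|pu|,|pv|\}$. If $\angle upv\ge\pi-\psi$, then $\exc(u,p,v)\le\psi^2a$. If $\angle upv\le\pi/2$, then $\exc(u,p,v)\ge a/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), consider an edge at the nearest earlier city. The sum telescopes, because its terms are the increments in the length of $\Gamma$ restricted to the inserted cities.

For (ii), a tour through $k\ge2$ such cities has length at least $k\rho$. Thus each of the at most $\Lambda$ scales in $(L/(2n),L]$ contributes at most $2L$ to $\sum_pr(p)$, and the smaller scales contribute at most $L$ together.

For (iii), let $b=\max\{|pu|,|pv|\}$. In the first case $(a+b)^2-|uv|^2\le ab\psi^2$, and in the second $|uv|\le\sqrt{a^2+b^2}\le b+a/2$.
\end{proof}

\paragraph{Flatness.}
For a closed ball $B$ that meets $\Gamma$, let $\beta(B)=\inf_\ell\sup_{w\in\Gamma\cap B}\dist(w,\ell)/\diam B$, where $\ell$ ranges over all lines. We use the following result, due to Jones~\cite{Jo90} in the plane and Okikiolu~\cite{Ok92} in fixed dimension. The dimension-free form is Schul's~\cite[Theorem~1.1]{Sc07}; for a complete proof see Badger and McCurdy~\cite[Theorem~1.3(ii)]{BM23}.

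\begin{theorem}\label{thm:jones}
Let $N_k$, $k\in\ZZ$, be maximal $2^{-k}$-separated subsets of $\Gamma$ with $N_k\subseteq N_{k+1}$. Then
\[
\sum_{k\in\ZZ}\ \sum_{w\in N_k}2^{-k}\,\beta\bigl(B(w,9\cdot2^{-k})\bigr)^2\lesssim L.
\]
\end{theorem}

For $z\in\Gamma$ and $\rho>0$, let $b(z,\rho)$ be the least $b$ such that $\Gamma\cap B(z,\rho)$ lies within distance $b\rho$ of a line through $z$, and fix such a line $\ell(z,\rho)$. Define
\[
\theta(z,\rho)=\min\Bigl\{\frac1{100},\ \sum_{i=0}^{J}b(z,2^i\rho)\Bigr\}.
\]

\begin{lemma}\label{lem:cone}
If $z,w\in\Gamma$ and $\rho/2<|zw|\le2^j\rho$, then the angle between the lines $zw$ and $\ell(z,\rho)$ is at most $7\sum_{i=0}^jb(z,2^i\rho)$.
\end{lemma}

\begin{proof}
We may assume that $j$ is minimal. Write $b_i=b(z,2^i\rho)$ and $\ell_i=\ell(z,2^i\rho)$. Since $\Gamma$ is connected, for each $i<j$ it has a point at distance exactly $2^i\rho$ from $z$. This point shows that the angle between $\ell_i$ and $\ell_{i+1}$ is at most $\frac\pi2(b_i+2b_{i+1})$. The angle between $zw$ and $\ell_j$ is at most $\frac\pi2\cdot2b_j$. These bounds add up to at most $2\pi\sum_{i\le j}b_i$.
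\end{proof}

Call a finite set $Z$ \emph{aligned} if each $z\in Z$ comes with a line $\ell_z$ through $z$ that makes an angle of at most $0.07$ with $zz'$, for all $z'\in Z\setminus\{z\}$.

\begin{lemma}\label{lem:aligned}
Let $Z$ be aligned. One can choose unit vectors $e_z$ along the lines $\ell_z$, with pairwise angles at most $0.28$, and a linear order on $Z$, such that $z'$ follows $z$ if and only if $\langle z'-z,e_z\rangle>0$. If $Z$ is $\rho$-separated, then $|Z|\le1+2\diam(Z)/\rho$.
\end{lemma}

\begin{proof}
Fix $z_0\in Z$ and $e_{z_0}$. Every $\ell_z$ is within angle $0.14$ of $\ell_{z_0}$, so every chord of $Z$ is within angle $0.21$ of $\ell_{z_0}$. Choose $e_z$ within angle $0.14$ of $e_{z_0}$, and order $Z$ by its projection onto $e_{z_0}$. This projection shrinks the distances in $Z$ by a factor of less than $2$.
\end{proof}

\begin{lemma}\label{lem:sum}
For each scale $\rho$, let $Z_\rho\subset\Gamma$ be $\rho$-separated. Then $\sum_\rho\sum_{z\in Z_\rho}\rho\,\theta(z,\rho)^2\lesssim J^2L$.
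\end{lemma}

\begin{proof}
For $z\in Z_\rho$, let $j(z)$ be the first $j\le J$ with $\sum_{i\le j}b(z,2^i\rho)>1/100$, or $J$ if there is none. By the Cauchy--Schwarz inequality,
\[
\theta(z,\rho)^2\le(J+1)\sum_{j\le j(z)}b(z,2^j\rho)^2.
\]
Fix $j$ and $\rho$, and put $\sigma=2^{-k}=2^j\rho/8$. Assign each $z\in Z_\rho$ with $j(z)\ge j$ to a point $w\in N_k$ within distance $\sigma$. Since $B(z,8\sigma)\subseteq B(w,9\sigma)$, we have $b(z,2^j\rho)\le5\beta(B(w,9\sigma))$.

The points assigned to one $w$ have pairwise distances at most $2^{j-2}\rho$. If $j=0$, there is at most one of them. If $j\ge1$, they are aligned by Lemma~\ref{lem:cone}, so there are $O(2^j)$ of them by Lemma~\ref{lem:aligned}. Therefore
\[
\sum_{z\in Z_\rho:\ j(z)\ge j}\rho\,b(z,2^j\rho)^2\lesssim\sum_{w\in N_k}\sigma\,\beta(B(w,9\sigma))^2.
\]
Sum over $\rho$ using Theorem~\ref{thm:jones}, and then over the $J+1$ values of $j$.
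\end{proof}

\paragraph{Triples of large excess.}
List the cities in the order of the final tour, starting at $p_1$. Given a scale $y$, partition this list greedily into maximal intervals, called \emph{$y$-blocks}, subject to two conditions:
\begin{itemize}
\item a block has diameter at most $\Lambda y$; and
\item $\exc(u,w,v)<y/4$ whenever $u,w,v$ occur in this order in a block.
\end{itemize}
Let $K(y)$ be the number of $y$-blocks.

\begin{lemma}\label{lem:blocks}
We have $\sum_yy\,K(y)\lesssim T$, where $y$ ranges over the scales in $(L/n,L]$.
\end{lemma}

\begin{proof}
For a scale $t$, choose a subsequence $P_t$ of the list, possibly empty, that maximizes its length as a polygonal chain minus $t$ times its number $k(t)$ of vertices. Let $V(t)\in[0,T]$ be the maximum. Since $V(t/2)\ge V(t)+tk(t)/2$, we have $\sum_tt\,k(t)\le2T$.

An interval of the list that contains a triple of excess at least $4t$ must contain a vertex of $P_t$. Otherwise, by the triangle inequality, adding the triple to $P_t$ would gain at least $4t$ in length at a penalty of $3t$.

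Extend each $y$-block except the last by the next city. An extended block contains either a triple of excess at least $y/4$ or two cities more than $\Lambda y$ apart. The extended blocks share no edges, and each city lies in at most two of them. Hence
\[
K(y)\le1+2k(y/16)+\frac{T}{\Lambda y}.
\]
Multiply by $y$ and sum over the at most $\Lambda$ scales, using $L\le T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We first set aside four kinds of cities, using $c(p)\le2r(p)$ each time.
\begin{itemize}
\item Those with $r(p)\le L/n$ cost at most $2L$ in total.
\item Those with $\exc(p^-,p,p^+)\ge r(p)/2$ cost at most $4L$, by Lemma~\ref{lem:basic}(i).
\item Those with $g(p)>\Lambda r(p)$ cost at most $2\sum_p\sqrt{r(p)g(p)/\Lambda}\lesssim\sqrt{LG}$, by Cauchy--Schwarz and Lemma~\ref{lem:basic}(ii).
\item Those with $\theta(p,\rho(p))=1/100$ cost $O(J^2L)$, by Lemma~\ref{lem:sum}.
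\end{itemize}
Call the remaining cities \emph{regular}.

Let $p$ be regular, and put $R(p)=\Lambda^4r(p)$. By Lemma~\ref{lem:cone}, every city at distance between $\rho(p)$ and $R(p)$ from $p$ is seen from $p$ within angle $0.07$ of the line $\ell_p=\ell(p,\rho(p))$. Such a city lies on one of two \emph{sides} of $p$, according to the ray of $\ell_p$ that it is close to. This applies to all earlier cities within distance $R(p)$, including $p^-$ and $p^+$. By Lemma~\ref{lem:basic}(iii), $p^-$ and $p^+$ lie on opposite sides.

An edge of the tour just before the insertion of $p$ \emph{passes} $p$ if its endpoints are within distance $R(p)$ of $p$ and on opposite sides. Let $s(p)$ be the least distance from $p$ to an endpoint of a passing edge, or $\infty$ if there is no such edge. If $s(p)<\infty$, then
\begin{equation}\label{eq:cost}
c(p)\lesssim\theta(p,\rho)^2s(p)\qquad\text{for every scale $\rho$ with }r(p)/\Lambda\le\rho<2s(p).
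\end{equation}
Indeed, if $\theta(p,\rho)=1/100$, this follows from $c(p)\le2r(p)\le2s(p)$. Otherwise, since $R(p)\le2^J\rho$, Lemma~\ref{lem:cone} applies to both endpoints of a passing edge. They subtend an obtuse angle at $p$, so this angle is at least $\pi-14\theta(p,\rho)$, and Lemma~\ref{lem:basic}(iii) gives~\eqref{eq:cost}.

Let $x(p)$ be the least scale with $x(p)\ge g(p)$. If $s(p)\le x(p)$, then the geometric mean of~\eqref{eq:cost} and $c(p)\le2r(p)$ gives $c(p)\lesssim\theta(p,\rho(p))\sqrt{\rho(p)g(p)}$. By Cauchy--Schwarz and Lemma~\ref{lem:sum}, these cities cost $O(J\sqrt{LG})$ in total.

\medskip\noindent\emph{Classes and groups.}
It remains to consider the regular cities with $s(p)>x(p)$. Assign such a city to the \emph{class} $(x,y)$, where $x=x(p)$ and $y$ is the smaller of $\Lambda x$ and the least scale that is at least $s(p)$. (If $s(p)=\infty$, then $y=\Lambda x$.) Every city in this class satisfies
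\begin{equation}\label{eq:class}
2x\le y\le\Lambda x,\qquad\frac{x}{2\Lambda}\le r(p)\le x,\qquad s(p)>\frac y2,\qquad R(p)\ge\frac{\Lambda^2y}{2}.
\end{equation}
Moreover, $L/n<y\le L$. To see the upper bound, note that if $y>L$, then all cities are within distance $L/2<R(p)$ of $p$. The tour has vertices on both sides of $p$, so $s(p)\le L/2$, contradicting~\eqref{eq:class}.

We also have
\begin{equation}\label{eq:cost2}
c(p)\lesssim\bigl(\theta(p,y/128)^2+1/\Lambda\bigr)\,y.
\end{equation}
This follows from~\eqref{eq:cost} if $s(p)\le y$, and from $c(p)\le2x=2y/\Lambda$ otherwise.

Split each class into \emph{groups} as follows. Among the remaining cities of the class, choose a \emph{center} $z$ that maximizes $\theta(z,y/128)$, and remove all remaining cities within distance $y/128$ of $z$ as one group. Repeat until the class is exhausted. The centers are $(y/128)$-separated, and each group has diameter at most $y/64$.

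For a group $Q$ with center $z$, put $\eta_Q=\bigl(\theta(z,y/128)^2+1/\Lambda\bigr)y$. Then $c(p)\lesssim\eta_Q$ for all $p\in Q$, by~\eqref{eq:cost2}. Apply Lemma~\ref{lem:sum} and Lemma~\ref{lem:basic}(ii) for each of the $O(J)$ values of $y/x$. Since $y$ takes at most $\Lambda$ values, summing over the groups of all classes gives
\begin{equation}\label{eq:eta}
\sum_Q\eta_Q\lesssim J^3L.
\end{equation}

Let $m_Q$ be the largest size of a $10x$-separated subset of $Q$. Such a subset is aligned, so $m_Q\le y/x$ by Lemma~\ref{lem:aligned}. The group is covered by $m_Q$ balls of radius $10x$. In one such ball, the cities of $Q$ with a given value $\rho(p)=\rho$ are aligned and $\rho$-separated, so there are $O(x/\rho)$ of them. By~\eqref{eq:class}, $\rho$ takes $O(J)$ values. Hence
\begin{equation}\label{eq:radii}
\sum_{p\in Q}r(p)\lesssim J\,m_Q\,x.
\end{equation}
Put $M=C_0J^2$, for a large absolute constant $C_0$. Call $Q$ \emph{light} if $m_Q\le M$, and \emph{heavy} otherwise.

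\medskip\noindent\emph{Light groups.}
For $p\in Q$ we have $c(p)\lesssim\sqrt{\eta_Qr(p)}\lesssim\sqrt{\eta_Qr(p)/x}\,\sqrt{g(p)}$. By Cauchy--Schwarz, \eqref{eq:radii}, and~\eqref{eq:eta}, the total cost of the light groups is at most a constant times
\[
\Bigl(JM\sum_Q\eta_Q\Bigr)^{1/2}\sqrt G\lesssim J^2\sqrt{MLG}.
\]

\medskip\noindent\emph{Heavy groups.}
We charge these to the blocks of the final tour. Fix a class $(x,y)$ that has a heavy group. This group contains two cities at least $10x$ apart, so $x\le y/640$.

\begin{claim}
Let $p$ be in the class $(x,y)$, and let $u$ be an earlier city with $|up|\le y/10$. Then all cities in the $y$-block of $u$ that are earlier than $p$ lie on the same side of $p$ as $u$.
\end{claim}

By~\eqref{eq:class}, the whole block is within distance $R(p)$ of $p$. Suppose that an earlier city $v$ of the block lies on the other side. Just before $p$ is inserted, the tour contains a path from $u$ to $v$ with all vertices in the block. The first edge of this path that changes sides passes $p$. Its first endpoint $w$ is on the side of $u$, and $|wp|\ge s(p)>y/2$. The angle $\angle wpv$ is obtuse, so $|wv|\ge|pv|$. Consequently,
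\[
\exc(u,w,v)\ge(|wp|-|up|)+|pv|-(|up|+|pv|)>y/4,
\]
which is impossible in a block. This proves the claim.

Now let $Q$ be a heavy group of the class. Take a $10x$-separated subset of size $m_Q$, and order it as in Lemma~\ref{lem:aligned}. By the Erd\H{o}s--Szekeres theorem~\cite{ES35}, it contains $k\ge\sqrt{m_Q}$ cities $z_1,\dots,z_k$ that are inserted in this order and are monotone in the linear order. After reversing all vectors $e_z$ if necessary, we may assume that they are increasing.

For $i<k$, let the \emph{tip} $u_i$ be the one of $z_i^-,z_i^+$ that lies on the positive side of $z_i$. It is earlier than $z_i$ and within distance $x$ of it. For every $j>i$, the tip $u_i$ is earlier than $z_j$, within distance $y/10$ of $z_j$, and on its negative side, because $|z_iz_j|\ge10x$. The claim has two consequences.
\begin{enumerate}
\item[(a)] The tips of $Q$ lie in distinct blocks. Indeed, for $i<j<k$, the tips $u_i$ and $u_j$ are earlier than $z_j$ and on opposite sides of it.
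\item[(b)] Every city $v$ in the block of $u_i$ that is earlier than $z_i$ satisfies $|vz_i|\le y/64$. Indeed, $v$ is on the positive side of $z_i$ and on the negative side of $z_k$. So $\angle z_ivz_k$ is obtuse, and $|vz_i|\le|z_iz_k|$.
\end{enumerate}

Fix a block. Among the tips that it contains, over all heavy groups of the class, choose one whose associated city $z_i$ is inserted last. All tips in the block are earlier than $z_i$, so by~(b) the centers of their groups are within distance $y/10$ of $z_i$. These centers are $(y/128)$-separated, and they are aligned because $y/128\ge x$. So there are $O(1)$ of them, and by~(a) the block contains $O(1)$ tips. Each heavy group has at least $\sqrt{m_Q}-1\ge\sqrt{m_Q}/2$ tips, and therefore
\[
\sum_{Q\text{ heavy in }(x,y)}\sqrt{m_Q}\lesssim K(y).
\]

By~\eqref{eq:radii} and $m_Q\le y/x$, the heavy groups of the class cost $O\bigl(J\sqrt{x/y}\;yK(y)\bigr)$. They exist only if $y/x>M$. Summing first over $y$ with Lemma~\ref{lem:blocks}, and then over the ratio $y/x$, we find that all heavy groups together cost $O(JT/\sqrt M)$. This is at most $T/2$ if $C_0$ is large enough.

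Collecting the estimates and using $G\ge L$, we obtain $T\le T/2+O(J^3\sqrt{LG})$, and the theorem follows.
\end{proof}

\section{Lower Bounds in the Plane}\label{sec:lower}

We now show that the exponent $1/2$ in Theorem~\ref{thm:random} is best possible.

\begin{theorem}\label{thm:lower}
For every sufficiently large $n$, there is a set of $n$ cities in the plane on which random insertion satisfies
\[
\EE\,T\gtrsim\frac{\sqrt{\log n}}{\log\log n}\,L,
\]
however ties are broken.
\end{theorem}

We first describe a recursive construction. Lemma~\ref{lem:opt} bounds its optimal tour, and Lemma~\ref{lem:gadget} describes how the heuristic behaves on it.

Until the end of the proof, we allow several cities to share a location, called a \emph{site}. When a city is inserted next to another city of the same site, we identify the two. The resulting edge of length zero at a site $w$ has excess $2|pw|$ at $p$, which is at least the excess of any other edge at $w$. So each comparison below that rules out an edge at $w$ also rules out this one.

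\paragraph{Construction of the gadget.}
Let $\delta>0$ be sufficiently small, and put
\[
\alpha=1/100,\qquad\mu=10^5\delta,\qquad\Delta=\delta/100.
\]
We define the gadget on the segment $e=uv$ with $u=(0,0)$ and $v=(1,0)$, and transfer it to other segments by similarity; see Figure~\ref{fig:gadget}. The \emph{rhombus} of $e$ is
\[
D(e)=\{(x,y):|y|\le\alpha\min(x,1-x)\}.
\]
Let $f=(\mu,0)$ and $f'=(1-\mu,0)$, and consider the ellipse $\{q:\exc(f,q,f')=2\delta\}$. Its major semiaxis is $A=1/2-\mu+\delta$, and its eccentricity is $\varepsilon=1-\delta/A<1$. Its upper half consists of the points $q(t)=(1-\mu+\delta-t,\,y(t))$, $0\le t\le2A$, where
\[
y(t)^2=\delta\Bigl(2-\frac\delta A\Bigr)\frac{t(2A-t)}A.
\]
Writing $t_*=\min\{t,2A-t\}$, we have
\begin{equation}\label{eq:ellipse}
|f'q(t)|=\delta+\varepsilon t,\qquad1.9\,\delta t_*\le y(t)^2\le4\delta t_*,\qquad y'(t)^2\le2\delta/t_*.
\end{equation}

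Let $N=\lfloor(2A-\mu)/\Delta\rfloor=\Theta(1/\delta)$ and $q_j=q(j\Delta)$. The \emph{sites of the gadget} are
\[
f,\ f',\ q_0,\ q_1,\ \dots,\ q_N,
\]
in this order. The segments $q_{j-1}q_j$ are called \emph{links}. By concavity, each link has length at most $\Delta+y(\Delta)\le0.21\delta$. A link is \emph{gentle} if both of its endpoints have $t_*\ge\mu$, and \emph{active} if both have $t_*\ge16\mu$. By~\eqref{eq:ellipse}, a gentle link has slope at most $\alpha$ in absolute value, and length at most $1.01\Delta$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05]
\draw[gray,dashed] (0,0)--(5,2.8)--(10,0);
\draw (0,0)--(1.73,0)--(8.27,0)--(2.242,0.964)--(3.2,1.299);
\draw[very thick] (3.2,1.299)--(4.375,1.477)--(5.625,1.477)--(6.8,1.299);
\draw (6.8,1.299)--(7.758,0.964)--(8.383,0.513)--(8.6,0)--(10,0);
\foreach \p in {(0,0),(1.73,0),(8.27,0),(8.6,0),(10,0),(8.383,0.513),(7.758,0.964),(6.8,1.299),(5.625,1.477),(4.375,1.477),(3.2,1.299),(2.242,0.964)}
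  \fill \p circle (1.4pt);
\node[below] at (0,0) {$u$};
\node[below] at (1.73,0) {$f$};
\node[below] at (8.2,0) {$f'$};
\node[below] at (8.7,0) {$q_0$};
\node[below] at (10,0) {$v$};
\node[below] at (2.2,0.9) {$q_N$};
\end{tikzpicture}
\caption{The path that replaces $uv$ in a successful gadget (not to scale). Active links are bold, and the upper boundary of the rhombus is dashed.}\label{fig:gadget}
\end{figure}

\paragraph{Construction of the instance.}
For a segment $e$, define multisets of cities $S_i(e)$ recursively. Let $S_0(e)=\emptyset$. The multiset $S_i(e)$ consists of $S_{i-1}(e')$ for every active link $e'$ of the gadget on $e$, together with cities at the sites of this gadget. We populate the sites in reverse order, from $q_N$ back to $f$. A site receives $N^3(k+1)$ cities, where $k$ is the number of cities placed in $S_i(e)$ so far.

The gadget \emph{succeeds} if its sites make their first appearances in the prescribed order, and all of them appear before any city of the multisets $S_{i-1}(e')$. For each site, the probability that one of the $k$ previously placed cities precedes all cities of the site is at most $N^{-3}$. Thus a gadget fails with probability at most $(N+3)/N^3\le2/N^2$.

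Let $h=\lfloor1/(\delta\ln(1/\delta))\rfloor$, and let $u_0v_0w_0$ be an equilateral triangle of unit side. The instance consists of $S_h(u_0v_0)$ and of cities at $w_0$, $v_0$, and $u_0$, populated in this order by the same rule. With probability at least $1-2/N^2$, the three corners appear before all other sites; in this case we say that the \emph{root succeeds}.

Since $|S_i|+1\le N(N^3+1)^{N+3}(|S_{i-1}|+1)$, the number $n_\delta$ of cities satisfies
\begin{equation}\label{eq:size}
\log n_\delta\lesssim hN\log N\lesssim\delta^{-2}.
\end{equation}

\begin{lemma}\label{lem:opt}
The following hold.
\begin{enumerate}
\item[(i)] The multiset $S_i(e)$ lies in $D(e)$ and avoids the endpoints of $e$.
\item[(ii)] For each $i<h$, the base segments of the gadgets at depth $i$ have total length at least $1/2$.
\item[(iii)] The optimal tour has length $L\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
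For (i), the horizontal distance from $q(t)$ to the nearer of $u$ and $v$ is $t_*+\mu-\delta$. By~\eqref{eq:ellipse},
\[
y(t)+\delta\le\alpha t_*+\delta/\alpha+\delta\le\alpha(t_*+\mu-2\delta).
\]
Hence $D(e)\setminus\{u,v\}$ contains the disk of radius $\delta$ about each $q_j$, and with it the rhombus of each active link. It also contains $f$ and $f'$. Now use induction on~$i$.

Let $\lambda$ be the total length of the active links in the unit gadget. Their horizontal extent and the bound on $y'$ in~\eqref{eq:ellipse} give
\[
1-34\mu\le\lambda\le1+2\int_\mu^A\frac{\delta}{t}\,dt\le1+2\delta\ln(1/\delta).
\]
For small $\delta$, it follows that $1/2\le\lambda^i\le8$ for all $0\le i\le h$. The base segments at depth $i$ have total length $\lambda^i$, which proves~(ii).

For (iii), take from every gadget the segments $uf$, $fq_N$, and $f'v$, and the links that are not active. By~\eqref{eq:ellipse}, their total length is $O(\delta)$ times the length of the base segment. Add the active links of the deepest gadgets and the segment $u_0w_0$. The union is connected, contains all sites, and has length at most $1+\lambda^h+O(\delta)\sum_{i<h}\lambda^i\lesssim1$. Traversing it twice gives a closed walk through all cities.
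\end{proof}

The next lemma confines the effect of a failed gadget to its own part of the tour. Let $e$ be the base segment of a multiset $S_i(e)$ in the construction. In a run of the heuristic, call $e$ \emph{sealed} if it becomes a tour edge before any city of $S_i(e)$ arrives, and the cities later inserted into the path that replaces $e$ are exactly those of $S_i(e)$, apart from repetitions of the endpoints of~$e$.

\begin{lemma}\label{lem:gadget}
If the root succeeds, then $u_0v_0$ is sealed. If $e$ is sealed and the gadget on $e$ succeeds, then its segment $ff'$ is an edge of the final tour, and all of its active links are sealed.
\end{lemma}

\begin{proof}
We begin with an observation. Let $e'$ be a segment, let $p\in D(e')$, and let $\tau$ be the distance from $p$ to the nearer endpoint of $e'$. Any polygonal path in $D(e')$ between the endpoints of $e'$ meets the line through $p$ perpendicular to $e'$, at distance at most $2\alpha\tau$ from $p$. Thus
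\begin{equation}\label{eq:own}
\text{some edge of the path has excess at most $4\alpha\tau=0.04\,\tau$ at $p$.}
\end{equation}

If the root succeeds, the tour is at first the triangle $u_0v_0w_0$. For $p\in D(u_0v_0)$, we have
\[
\exc(u_0,p,w_0)\ge|u_0p|\bigl(1-\cos(\pi/3-\alpha)\bigr)\ge0.4\,\tau,
\]
and likewise for the edge $v_0w_0$. By~\eqref{eq:own}, Lemma~\ref{lem:opt}(i), and induction on time, every city of $S_h(u_0v_0)$ enters the path that replaces $u_0v_0$. Repetitions of the corners are inserted next to their twins. So $u_0v_0$ is sealed.

Now suppose that $e=uv$ is sealed and its gadget succeeds. We need only compare edges of the path that replaces $e$.

\smallskip\noindent\emph{The sites of the gadget.}
The sites $f$, $f'$, and $q_0$ are inserted at cost zero, giving the path $u,f,f',q_0,v$. Assume that the current path is
\[
u,\ f,\ f',\ q_{j-1},\ \dots,\ q_0,\ v.
\]
We show that $q_j$ enters the edge $f'q_{j-1}$. By~\eqref{eq:ellipse}, this costs $c_j=|q_{j-1}q_j|+\varepsilon\Delta<\delta$. The edge $ff'$ has excess $2\delta$ at $q_j$, and the edge $uf$ has excess at least $|fq_j|\ge\mu-\delta$.

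The points $f',q_0,\dots,q_j$ are the vertices of a strictly convex polygon, whose boundary is their unique shortest tour. This boundary arises from the cycle $f',q_{j-1},\dots,q_0$ by inserting $q_j$ into $f'q_{j-1}$. Therefore every existing link has excess greater than $c_j$ at $q_j$, and $\exc(q_0,q_j,f')\ge c_j$. Finally,
\[
\exc(q_0,q_j,v)\ge|q_0q_j|+j\Delta>|q_0q_j|+\varepsilon j\Delta=\exc(q_0,q_j,f')\ge c_j.
\]
So $q_j$ is inserted as claimed, and we reach the path in Figure~\ref{fig:gadget}.

At no stage does an edge contain an already visited site of the gadget in its interior. The same is true of segments within the rhombi of the active links. Hence repetitions of these sites are inserted next to their twins.

\smallskip\noindent\emph{The cities of the active links.}
Let $e'$ be an active link, and let $p$ be a city of its multiset. By induction on time, the path that currently replaces any link lies in the rhombus of that link. By~\eqref{eq:own}, the path replacing $e'$ has an edge of excess at most $0.04\,\tau$ at $p$, where $0<\tau\le1.01\Delta$. We check that all other edges have larger excess.

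First consider an edge $ww'$ in the rhombus of another gentle link, say to the left of $e'$. We can walk from $p$ to $w$ by going to the left endpoint of $e'$, following gentle links, and taking a last step inside that rhombus. Every step is within angle $2\alpha$ of the leftward direction. So the same holds for $w-p$, and $|pw|\ge0.99\,\tau$. This applies to $w'$ as well, and Lemma~\ref{lem:basic}(iii) gives $\exc(w,p,w')\ge0.49\,\tau$.

A link that is not gentle has length at most $\delta$ and distance at least $14\mu$ from $p$. Its excess at $p$ is therefore greater than $\delta$.

There remain the edges $uf$, $ff'$, $f'q_N$, and $q_0v$. Let $q=q(t)$ be an endpoint of $e'$, so that $t_*\ge16\mu$. The edges $uf$ and $q_0v$ have excess at least $15\mu$ at $q$, and $ff'$ has excess $2\delta$. For $f'q_N$, note that by~\eqref{eq:ellipse} the height of $q$ is at least $1.37\sqrt{\delta t_*}$, while that of $q_N$ is at most $0.51\sqrt{\delta t_*}$. Hence the distance $H$ from $q$ to the almost horizontal line $f'q_N$ is at least $0.8\sqrt{\delta t_*}$. One of $f'$ and $q_N$ is within distance $1.01\,t_*$ of $q$, so
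\[
\exc(f',q,q_N)\ge\frac{H^2}{2\cdot1.01\,t_*}\ge\frac\delta4.
\]
The excess of an edge is a $2$-Lipschitz function of the point, and $|pq|\le1.01\Delta$. Thus each of the four edges has excess at least $\delta/5>0.04\,\tau$ at $p$.

It follows that $p$ enters the path that replaces $e'$. So the active links are sealed, and $ff'$ is never subdivided.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a gadget. By the union bound, the probability that it succeeds together with all of its ancestors and the root is at least $1-2(h+1)/N^2\ge1/2$. In that event, Lemma~\ref{lem:gadget} shows that its segment $ff'$ is an edge of the final tour. This segment has $1-2\mu$ times the length of the base segment. By Lemma~\ref{lem:opt},
\[
\EE\,T\ge\tfrac12(1-2\mu)\cdot\tfrac12\,h\gtrsim\frac{L}{\delta\ln(1/\delta)}.
\]
Given $n$, take $\delta=C/\sqrt{\log n}$, where $C$ is large enough that~\eqref{eq:size} yields $n_\delta\le n$. Place the remaining $n-n_\delta$ cities at $u_0$; the probability estimates remain valid. This proves the bound for a multiset of cities.

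Finally, move the cities slightly so that they become distinct. There are only finitely many comparisons between excesses. For a small enough perturbation, every strict comparison keeps its outcome. Each run on the perturbed instance is then a run on the multiset under some way of breaking ties, and the lengths of the tours change arbitrarily little. Since our analysis holds for every way of breaking ties, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We close with two remarks and two questions.

\begin{enumerate}
\item The bound of Theorem~\ref{thm:random} also holds with high probability. For a fixed edge of $\Gamma$ and a fixed direction, the record events in its proof are independent. A Chernoff bound and a union bound give $G\lesssim L\log n$ with probability at least $1-1/n$, and Theorem~\ref{thm:gap} then applies.

\item The two proofs balance the same quantities. A gadget lengthens the optimum by a fraction of roughly $\delta$ and needs roughly $1/\delta$ cities to arrive in a prescribed order. Each such arrival accounts for a multiplicative factor in $n$. Ignoring logarithms of $1/\delta$, the optimum can absorb $1/\delta$ levels, which requires $\log n\approx\delta^{-2}$. The Cauchy--Schwarz steps in Section~\ref{sec:upper} show that no instance achieves a substantially better tradeoff.

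\item Theorems~\ref{thm:random} and~\ref{thm:lower} differ by a factor of $(\log\log n)^4$. Is the ratio of random insertion in the plane $\Theta(\sqrt{\log n})$?

\item The upper bound relies on the quadratic estimate in Lemma~\ref{lem:basic}(iii), which fails for the $\ell_1$ norm. What is the ratio of random insertion in the rectilinear plane?
\end{enumerate}

\end{document}
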